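\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}
\title[Bounds for Rankin--Selberg $L$-functions]{Bounds for Rankin--Selberg $L$-functions of arbitrary degrees with both conductors varying}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi_1$ and $\pi_2$ be cuspidal automorphic representations of $\GL(n_1)$ and $\GL(n_2)$ over $\Q$, with coprime conductors $M_1$ and $M_2$. We prove a subconvex bound for $L(1/2+it,\pi_1\times\pi_2)$ in the conductor aspect when $M_1^{1/n_1}$ and $M_2^{1/n_2}$ are close on a logarithmic scale. The degrees are arbitrary, and nothing is assumed about the ramified components. If a character $\chi$ has a smooth conductor $q$ large enough to make up the difference between these two numbers, we deduce a bound for $L(1/2+it,\pi_1\times\pi_2\otimes\chi)$ that is subconvex in $M_1$, $M_2$ and $q$ simultaneously.
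\end{abstract}

\maketitle

\section{Introduction and statement of results}

An automorphic $L$-function of conductor $Q$ is $O(Q^{1/4+\eps})$ at a given point of the critical line, and the subconvexity problem is to lower the exponent $1/4$. Michel and Venkatesh \cite{MV} solved it for $\GL(1)$ and $\GL(2)$. In higher rank, the known results restrict either the degree or the type of ramification.

For a fixed cusp form on $\GL(3)$ twisted by a Dirichlet character, Munshi treated factorable moduli \cite{Mun3} and then prime moduli \cite{Mun1}. Holowinsky and Nelson \cite{HN} simplified the latter proof. Lin \cite{Lin} built on their work to obtain $L(1/2+it,\pi\otimes\chi)\ll_{\pi,\eps}(q(|t|+1))^{3/4-1/36+\eps}$ for $\chi$ of prime conductor $q$. For more general twists to composite moduli, see \cite{LM}.

One can also let the levels of both factors of a Rankin--Selberg convolution grow. This was studied by Holowinsky and Munshi \cite{HM} for $\GL(2)\times\GL(2)$, by Kumar, Munshi and Singh \cite{KMS} for $\GL(3)\times\GL(2)$, and by Hou \cite{Hou} for $\GL(4)\times\GL(1)$. In each case the relative size of the two levels is restricted.

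In arbitrary rank, Nelson \cite{Nel} proved subconvexity for standard $L$-functions whose archimedean parameters all grow at the same rate. Related bounds for Rankin--Selberg $L$-functions and for unitary groups are due to Yang \cite{Yang} and Marshall \cite{Mar}. Hu and Nelson \cite{HuN} obtained a level aspect analogue of Nelson's theorem, which covers twists of a fixed form by characters of square conductor. They require the corresponding ``uniform growth'' condition at the ramified primes. It fails for the simplest kinds of ramification, for instance for every form of prime level.

This leaves the question of a level aspect bound in every degree with no local hypothesis. We prove such a bound when the two levels are balanced.

Let $\pi_1,\pi_2$ be unitary cuspidal automorphic representations of $\GL(n_1),\GL(n_2)$ over $\Q$, where $n_1n_2>1$, with coprime conductors $M_1,M_2$. Put
\[
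N=\mathrm{lcm}(n_1,n_2),\qquad \m_i=M_i^{1/n_i},\qquad Q=M_1^{n_2}M_2^{n_1}.
\]
Then $Q$ is the conductor of $L(s,\pi_1\times\pi_2)$. Let $B$ be an upper bound for $|t|$ and for the analytic conductors of $\pi_{1,\infty}$ and $\pi_{2,\infty}$.

\begin{thm}\label{main}
There is $\delta=\delta(N)>0$ such that, if $\m_1\leq \m_2\leq \m_1^{1+1/(2N)}$, then
\[
L\left(\tfrac12+it,\pi_1\times\pi_2\right)\ll_{N,B}Q^{1/4-\delta}.
\]
\end{thm}

A twist of smooth conductor can be shared between the two factors so as to balance them. This gives the following.

\begin{thm}\label{twist}
Let $\chi$ be a primitive Dirichlet character of conductor $q$ coprime to $M_1M_2$. Suppose that $\m_1\leq\m_2\leq q\m_1$, and that every prime power dividing $q$ is at most $(\m_1\m_2q)^{1/(4N+1)}$. Then
\[
L\left(\tfrac12+it,\pi_1\times\pi_2\otimes\chi\right)\ll_{N,B}\left(M_1^{n_2}M_2^{n_1}q^{n_1n_2}\right)^{1/4-\delta}.
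\]
\end{thm}

Both theorems are unconditional. The central characters and the ramified components are arbitrary, and we assume neither self-duality nor the Ramanujan conjecture. For example, Theorem \ref{main} applies to $\GL(6)\times\GL(4)$ with prime levels $M_1$ and $M_2$ such that $M_1^{2/3}\leq M_2\leq M_1^{25/36}$. In Theorem \ref{twist} one may fix $\pi_1$ and let $\pi_2$ vary, as long as $q\geq M_2^{1/n_2}$.

\begin{rem}
We do not solve the full level aspect problem. In particular, the theorems say nothing about a form of prime level against a fixed form without a twist, nor about twists of two fixed forms by a character of prime conductor. There is no saving in the archimedean parameters, and we have not optimized $\delta$ or the range of $\m_2$.
\end{rem}

We work with the Rankin--Selberg integral for $\GL(N)\times\GL(N)$, which has been used to study moments in \cite{Blo,DJN}. The idea of obtaining a power of an $L$-function by putting an Eisenstein series in a period is taken from \cite{MV,Nel}, and amplification by the central character appears in \cite{MV}. To these we add an elementary bilinear estimate for periodic functions on $\Z^N$. We also show that the new vector of $\pi\boxplus\cdots\boxplus\pi$ has little mass in the cusps, uniformly in $\pi$. This second point allows both factors to be Eisenstein series induced from varying forms, and so removes any relation between $n_1$ and $n_2$.

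\subsection*{Notation.} We write $e(x)=\exp(2\pi ix)$. The letter $\eps$ denotes a small positive number, not always the same, and $\sigma=1+\eps$. Implied constants may depend on $N$, $B$ and $\eps$, while exponents written $O(1)$ depend only on $N$. Vectors are rows, $\mathbf e_j=(0,\dots,0,1)\in\Z^j$, and $g^*$ is the inverse transpose of $g$. The group of upper triangular unipotent matrices in $\GL_j$ is $U_j$, and $K=K_\infty K_f$ is the standard maximal compact subgroup. We put $[\GL_j]=\GL_j(\Q)\backslash\GL_j(\A)^1$. The function $L(s,\cdot)$ has no archimedean factor, and $\Lambda=L_\infty L$.

After changing $t$ by a bounded amount, we assume that the central characters are trivial on $\R_{>0}$. We also assume that $Q$ is large, so that $M_1,M_2>1$ in Theorem \ref{main}.

\section{An outline of the proof}

Put $b_i=N/n_i$, and let $\Pi_i$ be the isobaric sum of $b_i$ copies of $\pi_i$. It is a representation of $\GL(N)$ of conductor $C_i=M_i^{b_i}=\m_i^N$, and
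\[
L(s,\Pi_1\times\Pi_2)=L(s,\pi_1\times\pi_2)^{b_1b_2}.
\]
For this sketch suppose that $C_1\approx C_2\approx C$.

The new vector of $\Pi_i$ can be viewed as a function $f_i(g,v)$ of a lattice $\Z^Ng$ and a vector $v$ modulo $C_i$. It is homogeneous in $v$, and has size about $1$. The sum of the first $R^N$ coefficients of $L(s,\Pi_1\times\Pi_2)$ is essentially
\[
\mathcal I(R)=\int_{\SL_N(\Z)\backslash\SL_N(\R)}\sum_{|vg|\leq R}f_1(g,v)f_2(g,v)\,\dd g.
\]
We have to improve on the bound $\mathcal I(R)\ll R^N$ when $R\approx C$.

Fix $g$. Up to a factor depending only on $\ell$, the function $f_1$ is unchanged by $v\mapsto \ell v+C_1h$. We average over primes $\ell\sim L$ and vectors $|hg|\leq L$, and remove $f_1$ by the Cauchy--Schwarz inequality. The diagonal saves $L$. Poisson summation turns the other terms into $L^{O(1)}$ complete sums
\[
C_2^{-N}\sum_{v\bmod C_2}f_2(v+\lambda h)\overline{f_2(v)}\,e(v\cdot w/C_2),\qquad (h,w)\neq(0,0),\quad(\lambda,C_2)=1 .
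\]
When $h\cdot w\neq0$, the homogeneity of $f_2$ alone saves about $C_2^{1/4}$ in these sums. So we may take $L$ to be a small power of $C$.

It remains to treat the terms with $h\cdot w=0$, and the lattices that have many short vectors. For both we need to bound the mass of $|f_i|^2$ weighted by a count of short vectors. For a cusp form this follows from Rankin--Selberg theory. For an Eisenstein series the constant terms also contribute, and they contain $L(1/2,\pi_i\times\widetilde\pi_i)$, for which only the convexity bound is available. A local computation shows that this $L$-value comes with a power of the conductor that more than cancels the convexity bound.

\section{Some lemmas}

In this section $\pi$ is a unitary cuspidal representation of $\GL(n)$, $n\leq N$, of conductor $M>1$ and of bounded archimedean conductor. Let $S$ consist of $\infty$ and the primes dividing $M$.

Each $\pi_v$ is induced from representations $\delta_k|\det|^{\theta_k}$ with $\delta_k$ in the unitary discrete series. The multiset $\{(\delta_k,\theta_k)\}$ is stable under changing the sign of the exponents, and by \cite{LRS,MS}
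\begin{equation}\label{theta}
|\theta_k|\leq \frac12-\frac1{n^2+1}.
\end{equation}
Thus $\pi_\infty$ lies in one of finitely many compact families. All archimedean vectors below are $K_\infty$-finite and are taken constant in these families, locally in the parameters. This makes the archimedean estimates uniform.

The following convexity bounds come from Li's estimate at the edge of the critical strip \cite{Li}.

\begin{lem}\label{convexity}
Let $\prod_p p^{a_p}$ be the conductor of $\pi\times\widetilde\pi$. For $0\leq\Re s\leq\sigma$, both $(s-1)L(s,\pi\times\widetilde\pi)$ and $s(s-1)\Lambda(s,\pi\times\widetilde\pi)$ are
\[
\ll M^\eps(1+|s|)^{O(1)}\prod_pp^{a_p(1-\Re s)/2}.
\]
In the same range, the entire function $\mathcal L(s):=Q^{(s-1)/2}L(s,\pi_1\times\pi_2)$ is $\ll Q^\eps(1+|s|)^{O(1)}$.
\end{lem}

On the Whittaker model of an irreducible generic unitary representation $\Pi$ of $\GL_j(\Q_v)$, the norm
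\[
\|W\|^2=\int_{U_{j-1}\backslash\GL_{j-1}}|W(\diag(a,1))|^2\dd a
\]
is invariant \cite{Ber,Bar}. Put $\widetilde W(g)=W(w_0g^*)$, where $w_0$ is the long Weyl element. Then $\|\widetilde W\|=\|W\|$. Indeed, the ratio is a constant $c(\Pi)$ with $c(\Pi)c(\widetilde\Pi)=1$, and complex conjugation gives $c(\Pi)=c(\widetilde\Pi)$.

Let $K_1(C)=\{k\in K_f:\mathbf e_Nk\equiv\mathbf e_N\bmod C\}$. We use the same symbol for its local factors.

\begin{lem}[\cite{JPSS81,Mat}]\label{new}
Let $\Pi$ be an irreducible generic representation of $\GL_N(\Q_p)$ of conductor $p^c$, with $L(s,\Pi)=\prod_k(1-\alpha_kp^{-s})^{-1}$. It has no nonzero vector fixed by $K_1(p^{c'})$ with $c'<c$. The vectors fixed by $K_1(p^c)$ are the multiples of one Whittaker function $W^\circ$, with $W^\circ(1)=1$. For $\lambda\in\Z^{N-1}$, the value $W^\circ(\diag(p^\lambda,1))$ is zero unless $\lambda$ is a partition, and then equals $\delta_{\mathrm{Bor}}^{1/2}(\diag(p^\lambda,1))s_\lambda(\alpha)$, where $s_\lambda$ is the Schur polynomial.
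\end{lem}

If $c\geq1$ there are at most $N-1$ parameters $\alpha_k$. For unitary $\Pi$, Cauchy's identity then gives
\begin{equation}\label{newnorm}
\|W^\circ\|^2=\prod_{k,l}(1-\alpha_k\overline{\alpha_l}p^{-1})^{-1}.
\end{equation}

For $j=nb\leq N$ and $\s\in\mathbb C^b$, consider the representation of $\GL_j(\A)$ unitarily induced from $\pi|\det|^{s_1}\otimes\cdots\otimes\pi|\det|^{s_b}$. We realize $\pi$ in its Whittaker model, and identify a section $\xi$ with its restriction to $K$, which does not involve $\s$. All our sections are the normalized spherical ones outside $S$, and we put $\|\xi\|^2=\int_{K_S}\|\xi(k)\|^2\dd k$. Let $W_v(\xi_v,\s)$ be the Jacquet integral, which is entire in $\s$, and let $E(\xi,\s)$ be the Eisenstein series. Put
\[
\mathcal E(\xi,\s)=E(\xi,\s)\prod_{i<i'}L^S(1+s_i-s_{i'},\pi\times\widetilde\pi),\qquad \mathcal V(\s)=\prod_{i<i'}(s_i-s_{i'}).
\]
The Whittaker coefficient of $\mathcal E(\xi,\s)$ is $\prod_{v\in S}W_v(\xi_v,\s)\prod_{p\notin S}W_p^\circ$; see \cite{Sha}. Integrals $\int\dd\s$ are over purely imaginary $\s$ with $\sum s_i=0$. If $b=1$ there is no integral, and $\mathcal E$ is a cusp form.

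\begin{lem}\label{Eis}
Let $\s$ be purely imaginary.

(1). We have $\|W_v(\xi_v,\s)\|=c_v\|\xi_v\|$, with $c_v\asymp1$ independent of $\s$ and $\xi_v$.

(2). For any family of sections $\xi(\s)$,
\[
\Big\|\int\mathcal V(\s)\mathcal E(\xi(\s),\s)\,\dd\s\Big\|^2_{L^2([\GL_j])}\ll M^\eps\int(1+|\s|)^{O(1)}\|\xi(\s)\|^2|\dd\s|.
\]

(3). Suppose that $\xi$ is fixed by the principal congruence subgroup of level $M^N$ and has $K_\infty$-types in a fixed finite set. Then the Whittaker coefficient $W$ of $\mathcal E(\xi,\s)$ satisfies
\[
\int_{U_{j-1}(\A)\backslash\GL_{j-1}(\A)}|W(\diag(a,1))|^2|\det a|^{\sigma-1}\dd a\ll M^\eps(1+|\s|)^{O(1)}\|\xi\|^2,
\]
and so does $\widetilde W$.
\end{lem}

\begin{proof}
Part (1) is in \cite[Appendix A]{FLO}; the constant $c_v$ comes from the normalization of measures. Part (2) follows from Langlands' inner product formula \cite{MW95}, the Rankin--Selberg formula for the Petersson norm on $\pi$ \cite{JS81}, and Lemma \ref{convexity}.

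In (3), the primes outside $S$ contribute at most $L^S(\sigma,\pi\times\widetilde\pi)^{b^2}\ll M^\eps$. At $p\mid M$ we have $|\det a|_p\leq|M|_p^{-N^3}$ on the support of $W$. So $|\det a|_p^{\sigma-1}$ can be removed at a total cost $M^\eps$, and (1) applies. At $\infty$, write $a$ in Iwasawa coordinates. Then $\det a$ is a monomial in the simple roots, and multiplying $W$ by a simple root amounts to differentiating it. Hence the integral is bounded by the squared norms of $W$ and finitely many of its derivatives, and (1) applies again.
\end{proof}

Finally we need an estimate for complete sums. Give $(\Z/C\Z)^N$ the uniform probability measure, and let $\mathcal H_C$ be its $L^2$-space. For $F\in\mathcal H_C$, $h,w\in\Z^N$ and $d\mid C$, put
\[
\mathcal C_F(h,w)=C^{-N}\sum_{v\bmod C}F(v+h)\overline{F(v)}\,e\Big(\frac{v\cdot w}C\Big),
\]
and define two orthogonal projections by
\[
\mathsf A_{h,d}F(v)=\frac1d\sum_{i\bmod d}F\Big(v+\frac{iC}{d}h\Big),\qquad \mathsf B_{w,d}F(v)=1_{d\mid v\cdot w}F(v).
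\]
Call $F$ \emph{homogeneous} if $F(av)=\omega(a)F(v)$ for all $(a,C)=1$, where $\omega$ is a Dirichlet character.

\begin{lem}\label{complete}
If $F$ is homogeneous, then
\begin{equation}\label{c1}
\mathcal C_F(h,w)\ll C^{-1/4+\eps}(h\cdot w,C)^{1/4}\|F\|^2 .
\end{equation}
If moreover $h\cdot w=0$, then
\begin{equation}\label{c2}
\mathcal C_F(h,w)\ll C^\eps\sum_{d\mid C}(d/C)^{1/2}\min\left(\|\mathsf A_{h,d}F\|^2,\|\mathsf B_{w,d}F\|^2\right).
\end{equation}
\end{lem}

\begin{proof}
Let $\mathsf X$ be translation by $h$, and $\mathsf Y$ multiplication by $e(v\cdot w/C)$. The substitution $v\mapsto av$ gives $\mathcal C_F(h,w)=\mathcal C_F(\bar ah,aw)$. Hence $\mathcal C_F(h,w)=\langle \mathsf TF,F\rangle$, where $\mathsf T$ is the average of $\mathsf Y^a\mathsf X^{\bar a}$ over the units $a$ modulo $C$.

We have $\mathsf X\mathsf Y=e(h\cdot w/C)\mathsf Y\mathsf X$. Put $C'=C/(h\cdot w,C)$. An irreducible subspace for $\mathsf X$ and $\mathsf Y$ has dimension $C'$, and on it $\mathsf Y^y\mathsf X^x$ has trace zero unless $C'$ divides $x$ and $y$. On such a subspace $\|\mathsf T\|^4\leq\mathrm{tr}\,(\mathsf T\mathsf T^*)^2$. This is at most $C'$ times the probability that four units satisfy
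\[
a_1+a_2\equiv a_3+a_4,\qquad \bar a_1+\bar a_2\equiv\bar a_3+\bar a_4\pmod{C'}.
\]
That is the count in Kloosterman's fourth moment. By Weil's bound the probability is
\[
\ll C'^{-6+\eps}\sum_{x,y\bmod C'}|S(x,y;C')|^4\ll C'^{-4+\eps}\sum_{x,y\bmod C'}(x,y,C')^2\ll C'^{-2+\eps},
\]
which proves \eqref{c1}.

If $h\cdot w=0$, then $\mathsf X$ and $\mathsf Y$ commute. On the joint eigenspace with eigenvalues $e(x/C)$ and $e(y/C)$, the operator $\mathsf T$ is a normalized Kloosterman sum, of size $\ll C^{-1/2+\eps}(x,y,C)^{1/2}$. Since $\mathsf A_{h,d}$ projects onto the eigenspaces with $d\mid x$, and $\mathsf B_{w,d}$ onto those with $d\mid y$, we get \eqref{c2}.
\end{proof}

\section{Reducing the $L$-function to $\mathcal I(R)$}\label{reducing}

Let $\pi$ be $\pi_1$ or $\pi_2$, and put $b=N/n$ and $C=M^b$. Let $p^c\,\|\,M$ with $c\geq1$. For imaginary $\s$ the induced representation at $p$ is irreducible \cite{Ber}, and it is generic of conductor $p^{bc}$. So the sections fixed by $K_1(p^{bc})$ form a line. Choose a unit vector $\xi_p$ in it and put
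\[
J_p(\s)=W_p(\xi_p,\s)(1).
\]
By Lemma \ref{Eis}(1), \eqref{theta} and \eqref{newnorm}, we have $|J_p(\s)|\asymp1$ for imaginary $\s$. Let $\xi=\xi_\infty\otimes\xi_f$, where $\xi_f$ has the components $\xi_p$, and $\xi_\infty$ is a $K_\infty$-finite section to be chosen in Section \ref{choices}. Put
\[
\nu(\s)=\prod_{p\mid M}J_p(\s)^{-1}\prod_{i<i'}(L_\infty L^S)(1+s_i-s_{i'},\pi\times\widetilde\pi).
\]
The Whittaker coefficient of $\nu(\s)E(\xi,\s)$ is then $W_p^\circ$ at every prime.

Let $\phi$ be an entire function on the hyperplane $\sum s_i=0$ for which
\[
\|\phi\|:=\sup_{|\Re s_i|\leq1}(1+|\s|)^A|\phi(\s)|<\infty,
\]
where $A=A(N)$ is large. Define the wave packet
\[
\varphi=\int\phi(\s)\mathcal V(\s)\nu(\s)E(\xi,\s)\,\dd\s.
\]
It is a smooth function on $[\GL_N]$, right invariant under $K_1(C)$, and Lemma \ref{Eis}(2) gives $\|\varphi\|_2\ll M^\eps\|\phi\|$.

For $v$ primitive modulo $C$, choose $k_v\in K_f$ with $vk_v\equiv\mathbf e_N\bmod C$, and set
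\[
f(g,v)=\varphi(gk_v).
\]
Set $f(g,v)=0$ for the other $v$. This does not depend on the choice of $k_v$. We write $f(g)\in\mathcal H_C$ for $f(g,\cdot)$. Then $f(g)$ is homogeneous, and
\begin{equation}\label{equivariance}
f(gk,v)=f(g,vk^{-1})\qquad(k\in K_f).
\end{equation}
Let $X=\SL_N(\Z)\backslash\SL_N(\R)=[\GL_N]/K_f$. We have
\begin{equation}\label{mass}
\int_X\|f(g)\|^2\dd g\ll M^\eps\|\phi\|^2.
\end{equation}

Carry out this construction for $\pi_1$ and $\pi_2$, with weights $\phi_1(\s)$ and $\phi_2(\s')$. For $\Phi\in C_c^\infty(\R^N\setminus\{0\})$ and $R>0$ define
\begin{equation}\label{IR}
\mathcal I(R)=\int_X\sum_{v\in\Z^N}f_1(g,v)f_2(g,v)\Phi\Big(\frac{vg}R\Big)\dd g.
\end{equation}
This converges absolutely, by \eqref{mass} and the case $d=1$ of Proposition \ref{short} below.

We recall how such integrals unfold. Let $P$ be the stabilizer of $\mathbf e_N$, and let $P_j$ be the standard parabolic subgroup with Levi factor $\GL_{N-j}\times\GL_j$. For an automorphic function $F$ and $1\leq j\leq N$, let $F^{(j)}$ be the Whittaker coefficient, on the factor $\GL_j$, of the constant term of $F$ along $P_j$. Let $V_j$ be the unipotent radical of the parabolic subgroup of type $(N-j,1,\dots,1)$. Applying Parseval's identity to one column after another, we get
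\begin{equation}\label{parseval}
\int_{P(\Q)\backslash\GL_N(\A)^1}\|F(g)\|^2\Theta(\mathbf e_Ng)\,\dd g=\sum_{j=1}^N\int_{\GL_{N-j}(\Q)V_j(\A)\backslash\GL_N(\A)^1}\|F^{(j)}(g)\|^2\Theta(\mathbf e_Ng)\,\dd g
\end{equation}
for $\Theta\geq0$. Only the left $P(\Q)$-invariance of $F$ is used. There is a corresponding bilinear identity.

Put $R_0=(C_1C_2)^{1/2}$, so that $R_0^N=Q^{b_1b_2/2}$. Let $Z(s,\s,\s')$ be the archimedean Rankin--Selberg integral formed from $\Phi$ and the archimedean Whittaker functions of $\nu_1(\s)E(\xi_1,\s)$ and $\nu_2(\s')E(\xi_2,\s')$, taken with opposite additive characters.

\begin{lem}\label{unfold}
For $\Re s=\sigma$ and a constant $c_N\neq0$,
\[
R_0^{-N}\int_0^\infty\mathcal I(R)\Big(\frac R{R_0}\Big)^{-Ns}\frac{\dd R}R=c_N\iint\phi_1(\s)\phi_2(\s')\,\mathcal G(s,\s,\s')\,\dd\s\,\dd\s',
\]
where
\[
\mathcal G(s,\s,\s')=\mathcal V(\s)\mathcal V(\s')Z(s,\s,\s')\prod_{i\leq b_1}\prod_{i'\leq b_2}\mathcal L(s+s_i+s'_{i'}).
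\]
\end{lem}

\begin{proof}
Let $\Phi_f$ be $[K_f:K_1(C_1C_2)]$ times the characteristic function of $\mathbf e_N+C_1C_2\widehat\Z^N$. Then
\[
\mathcal I(R)=\int_{P(\Q)\backslash\GL_N(\A)^1}\varphi_1(g)\varphi_2(g)\Phi(\mathbf e_Ng_\infty/R)\Phi_f(\mathbf e_Ng_f)\,\dd g.
\]
Apply the bilinear form of \eqref{parseval}. The function $\varphi_i^{(j)}$ vanishes unless $n_i\mid j$. Since $N=\mathrm{lcm}(n_1,n_2)$, only $j=N$ remains.

The Mellin transform in $R$ is therefore an integral over $\s,\s'$ of a product of local Rankin--Selberg integrals, and it converges absolutely by Lemma \ref{Eis}(3). At $p\nmid M_1M_2$ the local integral is the local $L$-factor. At $p\mid M_1M_2$ it is $\sum_\lambda s_\lambda(\alpha)s_\lambda(\beta)p^{-|\lambda|s}$ by Lemma \ref{new}, where $\lambda$ has at most $N-1$ parts, and $\alpha,\beta$ are the parameters of the two induced representations. One of these representations is unramified and the other has at most $N-1$ parameters. So Cauchy's identity gives the local $L$-factor again. Finally, $\prod_{i,i'}Q^{(s+s_i+s'_{i'}-1)/2}=R_0^{N(s-1)}$.
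\end{proof}

\section{Treatment of the constant terms}

We return to a single representation $\pi$, with the notation of Section \ref{reducing}. Our first task is to determine $J_p$. Write $L_p(s)=L(s,\pi_p\times\widetilde\pi_p)$ and
\[
L_p^\circ(s)=\prod_{k,l}(1-\alpha_k\overline{\alpha_l}p^{-s})^{-1},\qquad\text{where}\quad L(s,\pi_p)=\prod_k(1-\alpha_kp^{-s})^{-1}.
\]

\begin{lem}\label{Hp}
The quotient $H_p(s)=L_p^\circ(s)/L_p(s)$ is a polynomial in $p^{-s}$. If $x_p$ is its degree, then $H_p(s)\ll p^{x_p/4+\eps}$ for $\Re s=1-\sigma/2$.
\end{lem}

\begin{proof}
By \cite{JPSS83} and the symmetry of the exponents,
\[
L_p(s)=\prod_{k,l}L(s+\theta_k+\theta_l,\delta_k\times\widetilde\delta_l).
\]
The factor $L(s,\delta_k)$ is nontrivial only if $\delta_k$ is an unramified twist of a Steinberg representation, and then it has one inverse root $\gamma_k$. For two such indices, $\gamma_k\overline{\gamma_l}$ is an inverse root of $L(s,\delta_k\times\widetilde\delta_l)$. Hence $H_p(s)=\prod_{k,l}H_{kl}(s+\theta_k+\theta_l)$, where $H_{kl}$ is a polynomial that depends only on $\delta_k$ and $\delta_l$ and has inverse roots of modulus at most $1$.

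By symmetry, the pairs with $\theta_k+\theta_l<0$ account for at most half of the degree. So at most $x_p/2$ inverse roots of $H_p$ have modulus greater than $1$, and by \eqref{theta} these have modulus less than $p$.
\end{proof}

\begin{lem}\label{Jp}
Let $p^c\,\|\,M$ with $c\geq1$. There are $\mu=\mu(p)\in\Z^b$ and a constant $\kappa_p$ with $|\kappa_p|\asymp1$ such that
\begin{equation}\label{Jformula}
J_p(\s)=\kappa_p\,p^{-\mu\cdot\s}\prod_{i<i'}L_p^\circ(1+s_i-s_{i'})^{-1}.
\end{equation}
Moreover,
\begin{equation}\label{gap}
\mu_i-\mu_{i+1}\geq a_p+x_p+c\qquad(1\leq i<b).
\end{equation}
\end{lem}

\begin{proof}
Here $\s$ ranges over all of $\mathbb C^b$. The function $J_p$ is a Laurent polynomial in the $p^{-s_i}$. By Lemma \ref{Eis}(1), \eqref{newnorm} and analytic continuation,
\begin{equation}\label{JJ}
J_p(\s)\overline{J_p(-\overline\s)}=\kappa_p'\prod_{i\neq i'}L_p^\circ(1+s_i-s_{i'})^{-1},\qquad\kappa_p'\asymp1.
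\end{equation}

We claim that $J_p(\s)\neq0$ on the cone $\Re s_1\geq\dots\geq\Re s_b$. On this cone, two of the inducing representations $\delta_k|\det|^{\theta_k+s_i}$ that occur in increasing order of exponent have exponents differing by less than $1$. They are therefore unlinked and can be interchanged. So the induced representation is of Langlands type, and by \cite{JS83} the restriction of $W_p(\xi_p,\s)$ to $P(\Q_p)$ is nonzero. By Lemma \ref{new} and analytic continuation, this restriction is $J_p(\s)$ times an entire function of $\s$. The claim follows.

Each irreducible factor on the right of \eqref{JJ} with $i>i'$ vanishes somewhere on the cone, since $|\alpha_k\alpha_l|<p$. Thus none of them divides $J_p$. Unique factorization now gives \eqref{Jformula}.

Next we determine the support of $\xi_p$. Let $k\in\GL_N(\Z_p)$ with $\xi_p(k)\neq0$, and write $\mathbf e_Nk^{-1}=y=(y_1,\dots,y_b)$ with $y_i\in\Z_p^n$. Put
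\[
r_i=\min(bc,\mathrm{ord}\,y_1,\dots,\mathrm{ord}\,y_i),
\]
so that $r_0=bc$ and $r_b=0$. Suppose that $\gamma\in\GL_n(\Z_p)$ satisfies $y_i\gamma\equiv y_i\bmod p^{r_{i-1}}$. By choosing suitable blocks above $\gamma$, we can form an integral block upper triangular matrix that fixes $y$ modulo $p^{bc}$, has $\gamma$ as its $i$-th diagonal block, and agrees with the identity outside the $i$-th block column. Hence $\xi_p(k)\in\pi_p^{\otimes b}$ is fixed by $\gamma$ acting on the $i$-th factor. These $\gamma$ form a conjugate of the group $K_1(p^{r_{i-1}-r_i})$ of $\GL_n$, so $r_{i-1}-r_i\geq c$. As these differences sum to $bc$, we conclude that
\begin{equation}\label{support}
\mathrm{ord}\,y_i=(b-i)c\qquad(1\leq i\leq b).
\end{equation}

Put $z=s_i-s_{i+1}$. The intertwining operator that exchanges the blocks $i$ and $i+1$ multiplies $\xi_p$ by a scalar $m(z)$. For $\Re z$ large and $k$ as above,
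\[
m(z)\xi_p(k)=\int_{\mathrm{Mat}_n(\Q_p)}\xi_p\left(\begin{pmatrix}0&1\\1&u\end{pmatrix}k\right)\dd u,
\]
where the matrix sits in those two blocks and the two tensor factors are interchanged. Write this matrix as a block upper triangular matrix times $k'\in\GL_{2n}(\Z_p)$. The integrand depends on $\s$ only through the factor $|\det k'_{21}|_p^z$. It vanishes unless $y'=yk'^{-1}$ also satisfies \eqref{support}. In that case the relation $y_i=y_i'k'_{11}+y'_{i+1}k'_{21}$ shows that $k'_{21}$ annihilates a primitive vector modulo $p^c$, so $p^c\mid\det k'_{21}$. Therefore $m(z)=O(p^{-cz})$ as $z\to+\infty$, with $\pi_p$ fixed.

Let $\s^\dagger$ be $\s$ with $s_i$ and $s_{i+1}$ interchanged. Shahidi's formula for the local coefficient \cite{Sha84} reads
\[
J_p(\s)=\pm\gamma(z,\pi_p\times\widetilde\pi_p)\,m(z)\,J_p(\s^\dagger).
\]
The $\gamma$-factor is a constant times $p^{-a_pz}L_p(1-z)/L_p(z)$. Inserting \eqref{Jformula}, we find
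\[
p^{-(\mu_i-\mu_{i+1})z}H_p(1-z)=\mathrm{const}\cdot p^{-a_pz}m(z)\frac{L_p^\circ(1+z)}{L_p(z)}.
\]
As $z\to+\infty$, the last quotient tends to $1$ and $H_p(1-z)$ has order of magnitude $p^{x_pz}$. This gives \eqref{gap}.
\end{proof}

We can now prove the main result of this section.

\begin{prop}\label{short}
For $T\geq1$ and $d\mid C$, both
\[
\int_X\sum_{\substack{h\in\Z^N\\0<|hg|\leq T}}\|\mathsf A_{h,d}f(g)\|^2\dd g\qquad\text{and}\qquad\int_X\sum_{\substack{w\in\Z^N\\0<|wg^*|\leq T}}\|\mathsf B_{w,d}f(g)\|^2\dd g
\]
are $\ll\|\phi\|^2M^\eps T^{N+\eps}\left(d^{-1}+C^{-1/4}\right)$.
\end{prop}

\begin{proof}
Assume that $\|\phi\|=1$, and consider the first integral. We show that for every $T>0$ the primitive vectors $h$ contribute
\begin{equation}\label{primitive}
\ll M^\eps\Big(d^{-1}T^{N\sigma}+C^{-1/4}\sum_{1\leq j<N}T^{j\sigma}\Big).
\end{equation}
This suffices: we have $\mathsf A_{rh,d}=\mathsf A_{h,d/(r,d)}$, so we may replace $(T,d)$ by $(T/r,d/(r,d))$ and sum over $r\geq1$.

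Let $\Theta_T$ be the characteristic function of the adelic vectors that are primitive at every prime and have length at most $T$ at $\infty$. By \eqref{equivariance}, the contribution of the primitive vectors is the left side of \eqref{parseval}, with $\Theta=\Theta_T$ and $F(g)=\mathsf A_{\mathbf e_Ng_f,d}f(g)$. The projection depends only on $\mathbf e_Ng$, so $F^{(j)}(g)=\mathsf A_{\mathbf e_Ng_f,d}f^{(j)}(g)$.

We shall use the following inequality, for $H\geq0$ on $\R_{>0}U_j(\A)\backslash\GL_j(\A)$:
\begin{equation}\label{rankin}
\int_{U_j(\A)\backslash\GL_j(\A)^1}H(g)\Theta_T(\mathbf e_jg)\,\dd g\ll T^{j\sigma}\int_K\int_{U_{j-1}(\A)\backslash\GL_{j-1}(\A)}H(\diag(a,1)k)|\det a|^{\sigma-1}\dd a\,\dd k.
\end{equation}
It follows from the Iwasawa decomposition and $1_{|x|\leq T}\leq(T/|x|)^{j\sigma}$.

\emph{The term $j=N$.} The function $f$ is the wave packet attached to the $\mathcal H_C$-valued section $\boldsymbol\xi$, where $\boldsymbol\xi(v)$ is the right translate of $\xi$ by $k_v$ for primitive $v$, and is zero otherwise. For $p\mid C$ we have
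\[
\sum_{y\bmod p}\boldsymbol\xi(v+yC/p)=0,
\]
because no nonzero section is fixed by $K_1(C/p)$. So $\boldsymbol\xi$ and its finite Fourier transform are both supported on primitive vectors. The proportion of primitive $h\bmod C$ that are orthogonal modulo $d$ to a given primitive vector is at most $2/d$. Hence the average of $\|\mathsf A_{h,d}\boldsymbol\xi\|^2$ over primitive $h$ is $\ll1/d$. By $K_f$-invariance of the norm on sections, this quantity does not depend on $h$. Thus $\|\mathsf A_{\mathbf e_N,d}\boldsymbol\xi\|^2\ll1/d$.

Since $\|F^{(N)}\|$ is right $K_f$-invariant, \eqref{rankin}, Minkowski's inequality in $\s$ and Lemma \ref{Eis}(3) bound the term $j=N$ by $M^\eps d^{-1}T^{N\sigma}$.

\emph{The terms $j<N$.} We drop the projection. The term vanishes unless $j=nb''$, where $b=b'+b''$ and $b',b''\geq1$. Put
\[
a_y=\diag(y^{-1/(N-j)}1_{N-j},\,y^{1/j}1_j)\in\SL_N(\R).
\]
By the Iwasawa decomposition, the term is at most a constant times
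\begin{equation}\label{jterm}
\int_K\int_0^\infty\int_{[\GL_{N-j}]}\int_{U_j(\A)\backslash\GL_j(\A)^1}\frac{\|f^{(j)}(a_y\diag(m',m'')k)\|^2}{\delta_{P_j}(a_y)}\,\Theta_{Ty^{-1/j}}(\mathbf e_jm'')\,\dd m''\,\dd m'\,\frac{\dd y}y\,\dd k.
\end{equation}
Applying \eqref{rankin} in $m''$ produces the factor $T^{j\sigma}y^{-\sigma}$.

The constant term of $E(\xi,\s)$ along $P_j$ is a sum of Eisenstein series on the Levi factor, with sections $\mathcal M(\tau,\s)\xi$ and parameters $\z=\tau\s$ \cite{MW95}. Here $\mathcal M$ is the global intertwining operator. The permutation $\tau$ moves $b'$ of the indices to the front, and keeps the order within each of the two groups. The finite part of $\mathcal M(\tau,\s)\xi$ is a multiple of $\xi_f$. Comparing Whittaker coefficients in the functional equation of $E$, we therefore get
\[
\nu(\s)\mathcal M(\tau,\s)\xi=\nu(\z)\,(\mathcal R(\tau,\s)\xi_\infty)\otimes\xi_f.
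\]
By the archimedean formula for local coefficients \cite{Sha}, $\mathcal R$ is a constant multiple of the normalized intertwining operator. On each $K_\infty$-type, $\mathcal R$ is a product of rank one operators between discrete series. These are rational functions of their parameter \cite{Art}, bounded at infinity since they are unitary on the imaginary axis, and holomorphic where the real part exceeds $-1$ \cite{MW89}. By \eqref{theta}, $\mathcal R(\tau,\s)\xi_\infty$ is holomorphic and bounded as long as $\Re(s_i-s_{i'})\geq0$ for the pairs $i<i'$ inverted by $\tau$.

Write
\[
\z=(\z',\z'')+u\Big(-\frac{b''}b,\dots,-\frac{b''}b,\frac{b'}b,\dots,\frac{b'}b\Big),
\]
where $\z'\in\mathbb C^{b'}$ and $\z''\in\mathbb C^{b''}$ each have sum zero. The Eisenstein series on the Levi factor depends on $y$ through $\delta_{P_j}^{1/2}(a_y)y^u$. We move the $u$-integral to $\Re u=\sigma/2$. This increases $\Re(s_i-s_{i'})$ for the inverted pairs, so $\mathcal R$ has no pole. By Lemma \ref{Jp},
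\[
\nu(\z)=\prod_{p\mid M}\kappa_p^{-1}p^{\mu(p)\cdot\z}\prod_{i<i'}\Big(\Lambda(1+z_i-z_{i'},\pi\times\widetilde\pi)\prod_{p\mid M}H_p(1+z_i-z_{i'})\Big),
\]
so $\mathcal V(\z)\nu(\z)$ has no pole either.

Consider the new contour. The factors $L^S(1+z_i-z_{i'})$ with $i,i'$ in the same group turn the two Eisenstein series on the Levi factor into the series $\mathcal E$. The remaining factors attached to these pairs are $\ll M^\eps$. For each of the $b'b''$ other pairs we have $\Re(1+z_i-z_{i'})=1-\sigma/2$. By Lemmas \ref{convexity} and \ref{Hp}, each of them contributes
\[
\ll M^\eps(1+|\z|)^{O(1)}\prod_{p\mid M}p^{(a_p+x_p)/4}.
\]
On the other hand, \eqref{gap} gives, for $p^c\,\|\,M$,
\[
\mu\cdot\Re\z=-\frac{\sigma}{2b}\sum_{i\leq b'<i'}(\mu_i-\mu_{i'})\leq-\frac{a_p+x_p+c}{2b}\sum_{i\leq b'<i'}(i'-i)=-\frac{b'b''}4(a_p+x_p+c).
\]
The product of all these factors is thus $\ll M^{-b'b''/4+\eps}(1+|\z|)^{O(1)}$.

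In \eqref{jterm}, $|y^u|^2$ now cancels $y^{-\sigma}$. We apply Minkowski's inequality in $\z''$, Plancherel's formula in $y$, Lemma \ref{Eis}(2) in $m'$, and Lemma \ref{Eis}(3) in $m''$. The integral over $k$ then gives the squared norm of the section, which is $O(1)$. Hence \eqref{jterm} is
\[
\ll T^{j\sigma}M^{-b'b''/2+\eps}\ll T^{j\sigma}C^{-1/4}M^\eps,
\]
since $b'b''\geq b/2$. This proves \eqref{primitive}.

For the second integral we apply the same argument to $g\mapsto f(g^*)$. In the term $j=N$ we use Lemma \ref{Eis}(3) for $\widetilde W$, and the fact that $\boldsymbol\xi$ itself is supported on primitive vectors. For $j<N$, the map $g\mapsto w_0g^*w_0$ carries $P_j$ to $P_{N-j}$, and carries $a_y$ to the element $a_y$ attached to $P_{N-j}$. So the same contour shift applies, with the roles of the two factors of the Levi subgroup exchanged.
\end{proof}

\section{Treatment of $\mathcal I(R)$}

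Recall that $C_1\leq C_2$ are coprime. Put $\Delta=R/R_0+R_0/R$. Let $L$ be a fixed positive power of $Q$, and let $\mathcal P$ be the set of primes in $[L,2L]$ not dividing $C_1C_2$. Thus $|\mathcal P|\gg L/\log L$.

\begin{prop}\label{bilinear}
We have
\[
|\mathcal I(R)|^2\ll\|\phi_1\|^2\|\phi_2\|^2Q^\eps\Delta^{O(1)}R_0^{2N}\left(\frac1L+L^{2N}\Big(\frac{C_2}{C_1}\Big)^{N/2+1/8}C_2^{-1/4}\right).
\]
\end{prop}

\begin{proof}
Assume that $\|\phi_1\|=\|\phi_2\|=1$. Fix $g\in\SL_N(\R)$, and let $\mathcal N(T)$ be the number of $h\in\Z^N$ with $|hg|\leq T$. By Blichfeldt's principle and a covering argument,
\begin{equation}\label{count}
\mathcal N(L)\gg L^N,\qquad\mathcal N(2L)\ll\mathcal N(L),
\end{equation}
uniformly in $g$. Put $G(v)=f_2(g,v)\Phi(vg/R)$.

For $\ell\in\mathcal P$ and $h\in\Z^N$ we have $f_1(g,v)=\overline{\omega_1}(\ell)f_1(g,\ell v+C_1h)$, where $\omega_1$ is the character of $f_1$. We average this over $\ell\in\mathcal P$ and $|hg|\leq L$, and apply the Cauchy--Schwarz inequality in the variable $u=\ell v+C_1h$. This gives
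\[
\Big|\sum_vf_1(g,v)G(v)\Big|^2\leq\Sigma_1(g)\Sigma_2(g),
\]
where
\[
\Sigma_1(g)=\sum_{|ug|\ll L(R+C_1)}|f_1(g,u)|^2,\qquad
\Sigma_2(g)=\frac1{|\mathcal P|^2\mathcal N(L)}\sum_{\ell_1,\ell_2\in\mathcal P}\sum_{|hg|\leq2L}|\mathcal S(\ell_1,\ell_2,h)|,
\]
and
\[
\mathcal S(\ell_1,\ell_2,h)=\sum_{\ell_1v_1-\ell_2v_2=C_1h}G(v_1)\overline{G(v_2)}.
\]

Each residue class modulo $C_1$ occurs in $\Sigma_1$ at most $\mathcal N(O(L(1+R/C_1)))$ times. By \eqref{mass} and Proposition \ref{short} with $d=1$,
\begin{equation}\label{sigma1}
\int_X\Sigma_1(g)\,\dd g\ll Q^\eps\Delta^{O(1)}(LR_0)^N.
\end{equation}

Next suppose that $\ell_1\neq\ell_2$, and choose integers with $\ell_1\alpha-\ell_2\beta=1$. The solutions counted in $\mathcal S$ are
\[
v_1=\ell_2u+\alpha C_1h,\qquad v_2=\ell_1u+\beta C_1h,\qquad u\in\Z^N.
\]
By homogeneity, $f_2(g,v_1)\overline{f_2(g,v_2)}$ is a constant of modulus $1$ times
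\[
f_2(g,u+\overline{\ell_2}\alpha C_1h)\overline{f_2(g,u+\overline{\ell_1}\beta C_1h)},
\]
with inverses taken modulo $C_2$. The two shifts differ by $\lambda h$, where $\lambda=\overline{\ell_1\ell_2}C_1$ is a unit modulo $C_2$. This is where the coprimality of the conductors is essential. As a function of $ug$, the smooth weight is supported in a ball of radius $O(R/L)$, and its derivatives of order $i$ are $O((L/R)^i)$. Poisson summation modulo $C_2$ gives
\begin{equation}\label{poisson}
\mathcal S(\ell_1,\ell_2,h)\ll\Big(\frac RL\Big)^N\sum_{w\in\Z^N}\Big(1+\frac{|wg^*|}Y\Big)^{-2N}|\mathcal C_{f_2(g)}(\lambda h,w)|,\qquad Y:=1+\frac{LC_2}R.
\end{equation}
If $\ell_1=\ell_2=\ell$, then $\mathcal S$ vanishes unless $\ell\mid h$, in which case $v_1=v_2+C_1h/\ell$. So \eqref{poisson} holds with $\lambda=\bar\ell C_1$ and with $R^N$ in place of $(R/L)^N$.

It remains to estimate, uniformly for units $\lambda$,
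\[
\Omega=\int_X\frac1{\mathcal N(L)}\sum_{|hg|\leq2L}\sum_{w}\Big(1+\frac{|wg^*|}Y\Big)^{-2N}|\mathcal C_{f_2(g)}(\lambda h,w)|\,\dd g.
\]
We use \eqref{count} throughout, together with
\[
\sum_{d\mid C_2}(d/C_2)^{1/2}\left(d^{-1}+C_2^{-1/4}\right)\ll C_2^{-1/4+\eps}.
\]
The term $h=w=0$ contributes $\ll Q^\eps L^{-N}$, by \eqref{mass}. The terms with $w=0$ and $h\neq0$ contribute $\ll Q^\eps C_2^{-1/4}$, by \eqref{c2} and Proposition \ref{short}, since $\mathsf A_{\lambda h,d}=\mathsf A_{h,d}$.

Let $w\neq0$. Either $h\cdot w=0$, or $(\lambda h\cdot w,C_2)\leq|h\cdot w|\leq2L|wg^*|$. In both cases Lemma \ref{complete} gives
\[
\mathcal C_{f_2(g)}(\lambda h,w)\ll Q^\eps\Big(\frac{L|wg^*|}{C_2}\Big)^{1/4}\|f_2(g)\|^2+Q^\eps\sum_{d\mid C_2}\Big(\frac d{C_2}\Big)^{1/2}\|\mathsf B_{w,d}f_2(g)\|^2.
\]
This bound does not depend on $h$, so the sum over $h$ cancels the factor $1/\mathcal N(L)$. Applying Proposition \ref{short} with $T=2^iY$ for $i\geq0$, we obtain
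\[
\Omega\ll Q^\eps\left(L^{-N}+Y^{N+\eps}(LY/C_2)^{1/4}\right).
\]

The pairs with $\ell_1=\ell_2$ form a proportion $1/|\mathcal P|$ of all pairs. Hence
\[
\int_X\Sigma_2(g)\,\dd g\ll Q^\eps\frac{R^N}L\left(L^{-N}+Y^{N+\eps}(LY/C_2)^{1/4}\right).
\]
We multiply this by \eqref{sigma1} and use $Y\ll L\Delta(C_2/C_1)^{1/2}$. The Cauchy--Schwarz inequality on $X$ completes the proof.
\end{proof}

\section{The choices of the parameters and the weights}\label{choices}

The hypothesis of Theorem \ref{main} gives $C_2/C_1\leq C_2^{1/(2N+1)}$, so that
\[
(C_2/C_1)^{N/2+1/8}C_2^{-1/4}\leq C_2^{-1/(8(2N+1))}.
\]
Choose $L=C_2^{1/(8(2N+1)^2)}$. Since $Q\leq C_2^{2N}$, Proposition \ref{bilinear} gives
\begin{equation}\label{final}
\mathcal I(R)\ll\|\phi_1\|\|\phi_2\|\Delta^{O(1)}R_0^NQ^{-\delta_0}
\end{equation}
for all $R>0$, with some $\delta_0=\delta_0(N)>0$.

We now choose the weights so as to pick out one value of $\mathcal G$. For $D\geq2$ consider the entire function
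\[
k_D(z)=D^{z^2}\,\frac{D^z-D^{-z}}{2\pi iz}.
\]

\begin{lem}\label{point}
Let $0<\kappa\leq1/4$ and $-\kappa\leq x\leq1/4$. Suppose that $F$ is holomorphic and $O(1)$ on the rectangle $-\kappa\leq\Re z\leq\max(\kappa,x)$, $|\Im z|\leq1$, and that $F(z)\ll(1+|z|)^{O(1)}$ on the line $\Re z=x$. Then
\[
\int_{\Re z=x}F(z)k_D(z)\,\dd z=F(0)+O_\kappa(D^{-\kappa/2}).
\]
\end{lem}

\begin{proof}
For $|\Re z|\leq1/4$ and $|\Im z|\geq1$ we have $k_D(z)\ll D^{-(\Im z)^2/2}$. So the two tails, and any horizontal segments at height $\pm1$, contribute $O(D^{-1/2})$. Move the middle segment to $\Re z=\kappa$. There the part containing $D^{-z}$ is $O(D^{\kappa^2-\kappa})$. Move the part containing $D^z$ to $\Re z=-\kappa$, where it satisfies the same bound. The pole at $0$ contributes $F(0)$.
\end{proof}

Put $\kappa_0=1/(10N^2)$, $\kappa=\kappa_0/(10N)$ and $r=\kappa/(20N)$. Let $s^*=1-\kappa_0+it'$, where $|t'-t|\leq1$.

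By \eqref{theta}, the archimedean integral $Z(s,\s,\s')$ converges absolutely when $\Re s\geq1-2\kappa_0$ and all $|\Re s_i|,|\Re s_i'|\leq\kappa_0$. The convergence is locally uniform in all parameters, so $Z$ is holomorphic there; see \cite{Jac,BP}. At any given point it is nonzero for suitable data. By continuity and density, we may therefore choose $K_\infty$-finite $\xi_{1,\infty},\xi_{2,\infty}$ and $\Phi\in C_c^\infty(\R^N\setminus\{0\})$ with $Z(s^*,0,0)\neq0$. By compactness, finitely many choices suffice to ensure $|Z|\gg1$ on a neighbourhood of $(s^*,0,0)$ of size $\gg1$, for all the $t'$, $\pi_{1,\infty}$ and $\pi_{2,\infty}$ under consideration.

Use $s,s_1,\dots,s_{b_1-1},s_1',\dots,s'_{b_2-1}$ as coordinates. Let $(\hat s,\hat\s,\hat\s')$ lie in the polydisc of radius $r$ about $(s^*,0,0)$, and take
\[
\phi_1(\s)=\prod_{i<b_1}k_D(s_i-\hat s_i),\qquad\phi_2(\s')=\prod_{i<b_2}k_D(s_i'-\hat s_i').
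\]
Then $\|\phi_1\|\|\phi_2\|\ll D^{O(1)}$. Multiply the identity of Lemma \ref{unfold} by $k_D(s-\hat s)$ and integrate over $\Re s=\sigma$.

On the left, shifting the $s$-contour shows that the weight attached to $\mathcal I(R)$ is at most a power of $D$ times any fixed negative power of $\Delta$. So the left side is $\ll D^{O(1)}Q^{-\delta_0}$ by \eqref{final}.

On the right we apply Lemma \ref{point}, first in $s$ and then in each of the other coordinates. On the rectangles that occur, every $s+s_i+s'_{i'}$ has real part in $[0,\sigma]$, so $\mathcal G\ll Q^\eps$ by Lemma \ref{convexity}. On the original contour, $\mathcal G$ is at most $Q^\eps$ times a polynomial, by the Cauchy--Schwarz inequality and the archimedean estimate in Lemma \ref{Eis}(3). This lets us discard the tails in all variables before moving any contour. Each variable not yet treated costs a factor $O(D^{2r}\log D)$. The right side is therefore $c_N\mathcal G(\hat s,\hat\s,\hat\s')+O(Q^\eps D^{-\kappa/4})$.

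Taking $D$ to be a small power of $Q$, we conclude that
\[
\mathcal G\ll Q^{-\delta_1}
\]
on the polydisc, for some $\delta_1=\delta_1(N)>0$.

Restrict this to $s=s^*$ and $(\s,\s')=u(\mathbf a,\mathbf a')$, where $\mathbf a$ and $\mathbf a'$ are fixed vectors, each with distinct entries and sum zero. On a small circle $|u|=\mathrm{const}$ we have $|\mathcal V(\s)\mathcal V(\s')Z|\gg1$. The maximum principle in $u$, applied to the product of the values of $\mathcal L$, gives
\[
\mathcal L(s^*)^{b_1b_2}\ll Q^{-\delta_1}.
\]
Thus $\mathcal L\ll Q^{-\delta_1/N^2}$ on the right edge of the rectangle $0\leq\Re s\leq1-\kappa_0$, $|\Im s-t|\leq1$, while $\mathcal L\ll Q^\eps$ on the whole rectangle. The harmonic measure of that edge, seen from $1/2+it$, is positive and depends only on $N$. The two-constants theorem gives $\mathcal L(1/2+it)\ll Q^{-\delta}$ with $\delta=\delta(N)>0$. This proves Theorem \ref{main}.

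To deduce Theorem \ref{twist}, put $y=(\m_1\m_2q)^{1/(4N+1)}$ and consider factorizations $q=q_1q_2$ with $(q_1,q_2)=1$. Start from $q_1=1$, and move the prime power factors from $q_2$ to $q_1$ one at a time. The ratio $\m_2q_2/(\m_1q_1)$ begins at a value at least $1$ and ends at a value at most $1$. Each step divides it by at most $y^2$, so at some stage it lies in $[y^{-1},y]$. The smaller of $\m_1q_1$ and $\m_2q_2$ is then at least $(\m_1\m_2q/y)^{1/2}=y^{2N}$. Hence the larger is at most the smaller raised to the power $1+1/(2N)$.

Write $\chi=\chi_1\chi_2$ with $\chi_i$ primitive modulo $q_i$. The representations $\pi_i\otimes\chi_i$ have the coprime conductors $(\m_iq_i)^{n_i}$, and in one order or the other they satisfy the hypothesis of Theorem \ref{main}. Their Rankin--Selberg $L$-function is $L(s,\pi_1\times\pi_2\otimes\chi)$, and Theorem \ref{twist} follows.

\end{document}
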